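\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[plainpages,urlcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{rk}[subsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\tW}{\widetilde{W}}
\newcommand{\oH}{\overline{H}}
\newcommand{\G}{\Gamma}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\gr}{Gr}
\DeclareMathOperator{\DR}{DR}
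\DeclareMathOperator{\id}{id}

\begin{document}

\title[Non-abelian generic vanishing]{On non-abelian generic vanishing for singular projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a generic vanishing theorem for all Galois coverings of all complex projective varieties. The $L^2$-Betti numbers of a perverse sheaf vanish in every degree whose absolute value exceeds the largest dimension of a compact analytic subset of the covering, and this bound is sharp. It follows that a perverse sheaf with coefficients in characteristic zero has non-negative Euler characteristic on any projective variety with large fundamental group, as predicted by the conjecture of Arapura and Wang.
\end{abstract}

\maketitle

\section{Introduction}\label{s0}

The cohomology of rank one local systems on a projective variety is controlled by its subvarieties on which these local systems have finite monodromy. In degree one, D. Arapura, A. Dimca and R. Hain showed in \cite{ADH} that the positive dimensional components of the characteristic varieties of a normal variety come from fibrations over curves, just as for a smooth variety. In arbitrary degree one has the generic vanishing theorem, which goes back to M. Green and R. Lazarsfeld \cite{GL}. In the form due to T. Kr\"amer, R. Weissauer and C. Schnell, it says that a perverse sheaf on an abelian variety, twisted by a generic rank one local system, has cohomology only in degree zero, see \cite{KW}, \cite{Sch}, \cite{BSS}.

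These results see only the abelianization of the fundamental group. For a non-abelian quotient $\G$, the role of the generic character is played by the regular representation $\ell^2\G$, and generic Betti numbers become $L^2$-Betti numbers. The purpose of this paper is to show that {\it generic vanishing holds for every quotient of the fundamental group}, with no condition on the singularities of the variety or on the origin of the perverse sheaf.

The main test is the case where $X$ has {\it large fundamental group} in the sense of J. Koll\'ar \cite{Ko}, i.e. its universal covering has no compact analytic subset of positive dimension. The Arapura--Wang conjecture, which grew out of \cite{LMW} and \cite{AW} and is stated in this form in \cite[Conjecture 1.2]{DW}, predicts that $\chi(X,P)\geq 0$ for every perverse sheaf $P$ on such a projective manifold. Arapura and B. Wang proved the inequality under a curvature hypothesis, and also in the presence of a suitable rigid local system. Y. Deng and Wang \cite{DW} proved it when $\pi_1(X)$ has a large linear representation. For the constant sheaf, the $L^2$-Betti numbers were shown to be concentrated in the middle degree by M. Gromov \cite{Gr} for K\"ahler hyperbolic manifolds, and in \cite{CX}, \cite{JZ2} for K\"ahler manifolds of non-positive curvature. None of these hypotheses follows from largeness. According to \cite{O}, the universal covering need not even be Stein.

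\medskip

We now state the results. Let $X$ be a complex projective variety, possibly singular or reducible, and let $\tX\to X$ be a Galois covering with group $\G$. We set
$$d(\tX)=\max\{\dim F \ : \ F\subset \tX \text{ a compact analytic subset}\}.$$
For a constructible complex $K$ of $\C$-vector spaces on $X$, let $\oH^k(X,K)$ be the reduced $L^2$-cohomology of $\tX$ with coefficients in $K$, and let $b_k^{(2)}(X,K)$ be its von Neumann dimension. The definitions are recalled in section \ref{s1}. Our main result is the following.

\begin{thm}\label{thm1}
For every perverse sheaf $P$ on $X$ one has
$$b_k^{(2)}(X,P)=0 \quad\text{for } |k|>d(\tX).$$
Moreover, there is a perverse sheaf $P$ on $X$ such that $b_k^{(2)}(X,P)\neq 0$ for $k=\pm d(\tX)$.
\end{thm}

When $\G=\Z^r$, the number $b_k^{(2)}(X,P)$ is the dimension of $H^k(X,P\otimes L)$ for a generic $L\in\Hom(\G,\C^*)$. So the vanishing theorem quoted above is the case of the universal covering of an abelian variety. In general, Theorem \ref{thm1} shows that $X$ has large fundamental group if and only if the $L^2$-cohomology of all its perverse sheaves is concentrated in degree zero. This settles the Arapura--Wang conjecture for coefficients in characteristic zero, and extends it to singular varieties.

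\begin{cor}\label{cor1}
Let $X$ be a projective variety with large fundamental group, and let $P$ be a perverse sheaf on $X$ with coefficients in a field of characteristic zero. Then $\chi(X,P)\geq 0$.
\end{cor}

For the varieties studied in \cite{ADH} we obtain the following.

\begin{cor}\label{cor2}
Let $X$ be a normal (or just irreducible) projective variety of dimension $n$ with large fundamental group, and let $\tX$ be its universal covering. Then the following hold.
\begin{enumerate}
\item The reduced $L^2$ intersection cohomology of $\tX$, with coefficients in any local system $L$ on a smooth Zariski open subset of $X$, is concentrated in degree $n$. Hence $\sum_k(-1)^{n-k}\dim IH^k(X,L)\geq 0$.
\item The ordinary $L^2$-Betti numbers of $\tX$ vanish in degrees $k>n$.
\item If $X$ is a local complete intersection or a $\Q$-homology manifold, they vanish for all $k\neq n$, and $(-1)^n\chi(X)\geq 0$.
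\end{enumerate}
\end{cor}

An aspherical projective manifold has large fundamental group, so (3) contains the Singer and Chern--Hopf--Thurston conjectures for such manifolds. The next consequence concerns finite coverings only. Inequalities of the type in its second part were proposed in \cite{AMW}.

\begin{cor}\label{cor3}
Let $\G_1\supset\G_2\supset\cdots$ be normal subgroups of finite index in $\G$ with trivial intersection, and set $X_j=\G_j\backslash\tX$.
\begin{enumerate}
\item For every perverse sheaf $P$ on $X$ and $|k|>d(\tX)$, one has
$$\dim H^k(X_j,P)=o([\G:\G_j]).$$
\item If $d(\tX)=0$, then $\chi(X,\gr^F_p\DR(\mathcal M))\geq 0$ for every mixed Hodge module $\mathcal M$ on $X$ and every $p$.
\end{enumerate}
\end{cor}

We deduce Theorem \ref{thm1} by playing the weak Lefschetz theorem against the next result. A projective embedding of $X$ is fixed.

\begin{thm}\label{thm2}
Assume that $X$ is irreducible of dimension $n>d=d(\tX)$, and let $P$ be a simple perverse sheaf with support $X$. Let $X'$ be obtained by cutting $X$ successively with $d+1$ very general hypersurfaces of degree $n$. Then the restriction map $\oH^k(X,P)\to\oH^k(X',P|_{X'})$ is zero for every $k$.
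\end{thm}

The proof takes place on the quotient of $\tX\times\tX'$ by the diagonal action of $\G$. There the integral kernel of the restriction map is a class $\beta$ supported on a {\it compact} copy of $X'$. A dimension count shows that $\beta$ can be moved off every compact analytic subset. We then deform the K\"ahler metric in such a way that $\beta$ acquires two representatives with disjoint supports, one of almost minimal norm and one of bounded norm. Averaging the two shows that the minimal norm is zero.

Several ingredients have a history. The use of $L^2$ sections on a covering, together with the infinitesimal neighbourhoods of a compact subvariety, is taken from T. Napier and M. Ramachandran \cite{NR}. Concentrating the mass of a K\"ahler form along a subvariety is an idea of J.-P. Demailly and M. P\u aun \cite{DP}. The first part of Proposition \ref{propconv} rests on Gromov's bounded primitive argument \cite{Gr}. Its second part is an $L^2$ version of the curvature computation for the Hodge metric over the K\"ahler cone of a compact manifold, for which see \cite{CKS} and \cite{XW}. The logarithmic product in section \ref{s4} is that of K. Kato and T. Saito \cite{KaSa}. For the singularities of $P$ we rely on the work of T. Mochizuki.

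\medskip

Two questions remain open. Our method is analytic and says nothing about coefficients in positive characteristic, which the characteristic cycle method of \cite{DW} does cover in the linear case. We also do not treat coverings of open varieties with infinite monodromy at the boundary; see \cite{AT} and \cite{AMP} for recent results under curvature assumptions.

\section{Some basic facts on the $L^2$-cohomology of constructible sheaves}\label{s1}

From now on a Galois covering means a principal bundle under a countable discrete group. It need not be connected, so that it can be restricted to subvarieties. Sheaves, forms, metrics and divisors are pulled back to coverings without change of notation. We refer to \cite{Lu} for $L^2$-invariants and to \cite{E} for their constructible version.

Let $K\in D^b_c(X)$. A triangulation of $X$ adapted to $K$ shows that $R\G_c(\tX,K)$ is represented by a bounded complex $C(K)$ of finitely generated free $\C\G$-modules. This complex is unique and functorial up to homotopy. If $E$ is a $\C\G$-module, regarded also as a local system on $X$, then $E\otimes_{\C\G}C(K)$ computes $H^*(X,K\otimes E)$. By definition, $\oH^k(X,K)$ is the reduced cohomology of the Hilbert complex $\ell^2\G\otimes_{\C\G}C(K)$. Its dimension $b^{(2)}_k(X,K)$ is also the dimension, in the sense of \cite[Chapter 6]{Lu}, of $H^k(X,K\otimes\mathcal N\G)$, where $\mathcal N\G$ is the group von Neumann algebra. Counting ranks gives
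\begin{equation}\label{eqchi}
\chi(X,K)=\sum_k(-1)^k\,b_k^{(2)}(X,K).
\end{equation}
Verdier duality $\DD$ gives
\begin{equation}\label{eqdual}
C(\DD K)\simeq\Hom_{\C\G}(C(K),\C\G),\qquad b^{(2)}_k(X,\DD K)=b^{(2)}_{-k}(X,K).
\end{equation}
A distinguished triangle yields a weakly exact long sequence of reduced cohomology groups, by \cite[Theorem 1.21]{Lu}.

\begin{lem}\label{lemlef}
If $P$ is perverse and $H$ is a hypersurface, then the restriction map $\oH^k(X,P)\to\oH^k(X\cap H,P|_{X\cap H})$ is injective for $k<0$.
\end{lem}

\begin{proof}
Artin vanishing on a Stein manifold holds for weakly constructible perverse sheaves, see \cite[Theorem 10.3.8]{KS}. Hence $H^k_c(X\setminus H,P\otimes\ell^2\G)=0$ for $k<0$, and the weakly exact sequence gives the claim.
\end{proof}

Let $\tW\to W$ be a Galois covering of a projective variety with group $G$. Let $G'\subset G$ be any subgroup and set $Y=G'\backslash\tW$. For $K\in D^b_c(W)$, the groups $H^*_c(Y,K)$ are computed by $\C[G'\backslash G]\otimes_{\C G}C(K)$. The terms of this complex are finite sums of copies of $\C[G'\backslash G]$, so they carry $\ell^2$-norms. We call a class in $H^*_c(Y,K)$ {\it negligible} if it is represented by cocycles of arbitrarily small norm. Matrices over $\C G$ act as bounded operators. Hence this notion does not depend on the choice of $C(K)$, is preserved by morphisms in $D^b_c(W)$, and is unchanged by a proper direct image when the covering is pulled back from the target.

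Here is the case we need. Let $i:X'\to X$ be a closed subvariety and $\tX'$ its inverse image in $\tX$. The quotient
$$Y_0=\G\backslash(\tX\times\tX')$$
by the diagonal subgroup of $G=\G\times\G$ is a covering of $X\times X'$. The graph of $i$ lifts canonically to a compact subvariety $\Delta_0\cong X'$ of $Y_0$, and one has
\begin{equation}\label{eqgraph}
H^0_{\Delta_0}(Y_0,\DD K\boxtimes i^*K)=\Hom(i^*K,i^*K).
\end{equation}
Let $\gamma_K\in H^0_c(Y_0,\DD K\boxtimes i^*K)$ be the image of the identity.

\begin{lem}\label{lemkernel}
If $\gamma_K$ is negligible, then $\oH^*(X,K)\to\oH^*(X',i^*K)$ is zero.
\end{lem}

\begin{proof}
By the K\"unneth formula and \eqref{eqdual}, the groups $H^*_c(Y_0,\DD K\boxtimes i^*K)$ are computed by $\Hom_{\C\G}(C(K),C(i^*K))$. This is the usual identification of a kernel with the operator it defines, and it takes $\gamma_K$ to the homotopy class of the restriction map $r$. The $\ell^2$-norm of a matrix over $\C\G$ is the Hilbert--Schmidt norm $\|\cdot\|_2$ attached to the von Neumann trace. Let $p$ and $p'$ be the harmonic projections of the two Hilbert complexes. If $r_1$ is homotopic to $r$, then $p'rp=p'r_1p$, and so $\|p'rp\|_2\leq\|r_1\|_2$. It follows that $p'rp=0$.
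\end{proof}

To recognize negligible classes we use differential forms. Let $W$ be a projective manifold of pure dimension $N$ and $B\subset W$ a simple normal crossing divisor. Let $\kappa$ be a K\"ahler form of Poincar\'e type on $W\setminus B$. It is complete and has finite volume. Given a flat bundle $(V,\nabla)$ on $W\setminus B$ with a Hermitian metric, let $\LL(V)$ be the complex of fine sheaves on $W$ formed by the $V$-valued forms $a$ such that $a$ and $\nabla a$ are $L^2$ locally on $W$. We use the following results.

\begin{thm}[Mochizuki]\label{thmM}
Let $V$ be a local system on $W\setminus B$.
\begin{enumerate}
\item $V$ is semisimple if and only if it carries a tame pure imaginary pluriharmonic metric. Such metrics are stable under duals, tensor products and pull-backs by morphisms of quasi-projective manifolds.
\item For such a metric, write $\nabla=\nabla^u+\theta+\theta^\dagger$, with $\nabla^u$ unitary and $\theta$ the Higgs field. Then $\theta(\xi)$ is locally bounded on $W$ for every local holomorphic vector field $\xi$ which is logarithmic along $B$.
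\item For such a metric, there is an isomorphism $\LL(V)[N]\simeq\IC(V)$ extending the de Rham isomorphism on $W\setminus B$.
\item If $V$ is semisimple, the direct image of $\IC(V)$ by a morphism of projective varieties is a direct sum of shifted simple perverse sheaves.
\end{enumerate}
\end{thm}

For (1), (2) and (4) see \cite{M1}; the existence of the metric goes back to \cite{JZ1}. Assertion (3) is \cite[Theorem 1.3]{M2} at $\lambda=1$, where the twistor complex of a pure imaginary harmonic bundle is the de Rham complex of the minimal extension, by \cite{M1}. For variations of Hodge structure it is due to \cite{CKS} and \cite{KK}.

\begin{lem}\label{lemforms}
Let $V$ be semisimple, with a metric as in Theorem \ref{thmM}, and let $Y=G'\backslash\tW$ be a covering of $W$. If a class in $H^*_c(Y,\IC(V))$ is represented by closed forms in $\G_c(Y,\LL(V))$ of arbitrarily small $L^2$-norm, then it is negligible.
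\end{lem}

\begin{proof}
Since $\kappa$ is complete, Stokes' formula holds for the pairing $\int b\wedge a$ between $\LL(V)$ and $\LL(V^\vee)$. This pairing therefore defines a morphism $\IC(V)\to\DD\IC(V^\vee)$. It is an isomorphism, because it is one on $W\setminus B$.

Choose a $\C G$-linear quasi-isomorphism $C\to\G_c(\tW,\LL(V^\vee))[N]$, where $C$ is bounded, free and finitely generated. Let $a_1,\dots,a_l$ be the images of a basis. To $b\in\G_c(Y,\LL(V))$ associate the finitely supported functions
$$G'g\longmapsto\int_{\tW}b\wedge g\,a_j,\qquad j=1,\dots,l,$$
on $G'\backslash G$. With the usual signs, this defines a map of complexes
$$\G_c(Y,\LL(V))[N]\longrightarrow\C[G'\backslash G]\otimes_{\C G}\Hom_{\C G}(C,\C G)$$
which realizes the duality \eqref{eqdual}. Each $a_j$ is $L^2$ and is supported in finitely many translates of a fundamental domain. So, by the Cauchy--Schwarz inequality, this map is bounded from $L^2$ to $\ell^2$.
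\end{proof}

\section{A convexity property of the Hodge norm}\label{s2}

Let $U$ be a complex manifold of dimension $N$ and $(V,\nabla)$ a flat bundle on $U$ with a pluriharmonic metric. For a K\"ahler form $\kappa$ on $U$ and a closed $V$-valued $L^2$ form $b$, we set
$$\nu_\kappa(b)=\inf_a\|b+\nabla a\|^2_\kappa,$$
where $a$ runs over the smooth forms with compact support in $U$. If $\kappa$ is complete, the infimum does not change when we allow all $a$ with $a$ and $\nabla a$ in $L^2$, and it is the squared norm of the harmonic projection of $b$.

\begin{prop}\label{propconv}
Let $\kappa_s=\kappa_0+sA$, for $0\leq s\leq 1$, be K\"ahler forms on $U$, and assume that $\kappa_{1/2}$ is complete. Let $b$ be a closed $L^2$ form, and set $F(s)=\nu_{\kappa_s}(b)$ for $0<s<1$. Here and below, $L^2$ and boundedness refer to $\kappa_{1/2}$.
\begin{enumerate}
\item If $A$ is the differential of a bounded $1$-form, then $F$ is constant.
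\item If $A\wedge b=\nabla a$ for an $L^2$ form $a$, then $F(s)\leq e^{2Ns}F(s')$ whenever $0<s'\leq s\leq 1/2$.
\end{enumerate}
\end{prop}

\begin{proof}
The metrics $\kappa_s$ with $0<s<1$ are mutually bounded, hence complete. They have the same reduced $L^2$-cohomology $\HH$, on which they induce a family of inner products $g_s$ that is smooth in the operator norm. The bounded closed forms $\kappa_s$ and $A$ act on $\HH$ by bounded operators, which we denote by $L$ and $A$. Thus $L'=A$, where the prime stands for $d/ds$.

Fix $s$ and identify $\HH$ with the space of $L^2$ forms killed by the Laplacian of $\kappa_s$. By the K\"ahler identities for pluriharmonic metrics \cite[\S 2]{Si}, this space is stable under the pointwise Lefschetz operator and its pointwise adjoint. So the harmonic projection commutes with both. Let $\Lambda$ and $A^*$ be the adjoints of $L$ and $A$ on $(\HH,g_s)$, and set $T=[A,\Lambda]$. It follows that each of $A$, $A^*$, $T$ and $[T,\Lambda]$ is obtained by applying the corresponding pointwise operator and then the harmonic projection.

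At a point, write $\kappa_s=\sum_j\kappa^{(j)}$ and $A=\sum_ja_j\kappa^{(j)}$, with $\kappa^{(j)}=\frac i2dz_j\wedge d\bar z_j$. Let $L_j$ be multiplication by $\kappa^{(j)}$ and let $\Lambda_j$ be its adjoint. The operator $H_j=[L_j,\Lambda_j]$ acts as $m-1$ on a monomial containing $m$ of the two forms $dz_j$, $d\bar z_j$. Pointwise we have
$$T=\sum_ja_jH_j,\qquad [T,\Lambda]=-2\sum_ja_j\Lambda_j=-2A^*,$$
and the derivative of $\langle x,y\rangle_{\kappa_s}\kappa_s^N$ with respect to $s$ is $-\langle Tx,y\rangle_{\kappa_s}\kappa_s^N$. The derivative of a quotient norm can be computed on the representatives of minimal norm. Hence, on $\HH$, the operator $T$ is self-adjoint and
\begin{equation}\label{eqder}
g_s'(x,y)=-g_s(Tx,y),\qquad [T,\Lambda]=-2A^*.
\end{equation}

If $A=d\alpha$ with $\alpha$ bounded, then $A\wedge x=\nabla(\alpha\wedge x)$ for every closed $L^2$ form $x$. So $A$ and $T$ vanish on $\HH$, which proves (1).

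For (2), we differentiate $g_s(\Lambda x,y)=g_s(x,Ly)$ and find
$$\Lambda'=[T,\Lambda]+A^*=-A^*,\qquad\text{hence}\qquad T'=-[A,A^*].$$
Let $x\in\HH$ be the class of $b$. We may assume that $x\neq0$. By \eqref{eqder},
$$F'=-g_s(Tx,x),\qquad F''=\|Tx\|^2+\|A^*x\|^2-\|Ax\|^2.$$
Our hypothesis says that $Ax=0$. Therefore $FF''\geq (F')^2$, that is, $\log F$ is convex. Since $\kappa_0$ and $\kappa_1$ are positive, at $s=1/2$ we have $|a_j|\leq2$, and so $\|T\|\leq 2N$. It follows that $(\log F)'\leq 2N$ on $(0,1/2]$, which gives (2).
\end{proof}

What matters in (2) is that the constant depends only on $N$, however large $A$ may be.

\section{A vanishing criterion for Thom classes}\label{s3}

Let $W$, $B$ and $\kappa$ be as in section \ref{s1}. Let $V$ be a semisimple local system on $W\setminus B$, with a metric as in Theorem \ref{thmM}. We assume given the following data.
\begin{itemize}
\item A covering $Y=G'\backslash\tW$ of $W$ with no compact connected component.
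\item A compact complex submanifold $\Delta\subset Y$ of codimension $n$, which embeds in $W$ and is transversal to all strata of $B$.
\item A flat section $e$ of $V$ of bounded norm, defined on the complement of $B$ in a neighbourhood of $\Delta$.
\end{itemize}
The product of $e$ with the Thom class of $\Delta$ is a class in $H^{2n}_\Delta(Y,\LL(V))$. We denote it by $\beta$, and we use the same letter for its image in $H^{2n}_c(Y,\LL(V))$.

\begin{prop}\label{propkey}
If $\beta$ restricts to zero on every compact analytic subset of $Y$, then $\beta$ is negligible.
\end{prop}

Fix an ample line bundle $H$ on $W$ with a Fubini--Study metric. Thus there are sections $g_j$ of $H$ with $\sum|g_j|^2=1$. Let $\omega$ be the curvature form, with $d^c$ normalized so that $dd^c\log|\sigma|^2\geq-\omega$ for local holomorphic sections $\sigma$. We replace $H$ by a high power, once and for all, and we rescale $\kappa$ so that $\kappa\geq\omega$. Set $\nu=\nu_\kappa(\beta)$, computed on the complete manifold $Y\setminus B$. By Lemma \ref{lemforms}, it is enough to show that $\nu=0$. The proof uses three lemmas.

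\begin{lem}\label{lempoles}
For every $m\geq1$ there are a compact analytic set $Z\supset\Delta$ and a smooth function $u\leq-1$ on $Y\setminus Z$ with the following properties.
\begin{enumerate}
\item $dd^cu\geq-\omega$.
\item The sets $\{u\geq -C\}$ are compact subsets of $Y\setminus Z$.
\item $u\leq 2m\log\dist(\cdot,\Delta)+O(1)$ near $\Delta$, the distance being that of $\omega$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\cS$ be the Hilbert space of holomorphic sections of $H$ on $Y$ which are $L^2$ for $\omega$. Since $Y$ covers a compact manifold, the mean value inequality shows that every $\sigma\in\cS$ tends to $0$ at infinity, and that $\sup|\sigma|\leq C\|\sigma\|$. Since $H$ is sufficiently positive, H\"ormander's estimate on the complete manifold $(Y,\omega)$ gives, for each $y\in Y$, a section with $|\sigma(y)|=1$ whose norm is bounded independently of $y$, see \cite[Chapter VIII]{Dem}. So the Bergman function of $\cS$ is bounded below by a positive constant.

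Let $\cS_m\subset\cS$ be the closed subspace of sections vanishing to order at least $m$ along $\Delta$. It has finite codimension, because $\Delta$ is compact. The Bergman functions of $\cS$ and $\cS_m$ thus differ by a finite sum of terms $|\sigma|^2$, and this sum tends to $0$ at infinity. Hence the base locus $Z$ of $\cS_m$ is compact.

Let $(\sigma_j)$ be an orthonormal basis of $\cS_m$. The function $\sum_j2^{-j}|\sigma_j|^2$ is the squared norm of a Hilbert space valued holomorphic section. This section vanishes exactly on $Z$, vanishes to order at least $m$ along $\Delta$, and tends to $0$ at infinity. We take for $u$ the logarithm of this function, minus a large constant.
\end{proof}

Set $\psi=\frac14\big(u-\log(-u)\big)$. Then $\psi\leq u/4$, and
\begin{equation}\label{eqpsi}
dd^c\psi=\frac14\Big(1+\frac1{|u|}\Big)dd^cu+\frac{du\wedge d^cu}{4u^2}\ \geq\ -\frac\omega2+\frac{du\wedge d^cu}{4u^2}.
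\end{equation}
So the forms $\kappa_s=\kappa+s\,dd^c\psi$, for $0\leq s\leq1$, are K\"ahler forms on $U=Y\setminus(B\cup Z)$. For $s>0$ they are complete, since $\kappa_s\geq\kappa/2$ and the function $\log(-u)$, which tends to $+\infty$ at $Z$, has bounded gradient.

\begin{lem}\label{lemout}
For $0<s\leq1/2$ and $\epsilon>0$, the class $\beta$ has a representative $b_1$ with compact support in $Y\setminus Z$ such that $\|b_1\|^2_{\kappa_s}\leq e^{2Ns}\nu+\epsilon$.
\end{lem}

\begin{proof}
Since $\beta$ restricts to zero on $Z$, it has a representative $b\in\G_c(Y\setminus Z,\LL(V))$.

The number $\nu_\kappa(b)$ is the same whether it is computed on $U$ or on $Y\setminus B$. Indeed, $Z$ is a nowhere dense analytic set, as $Y$ has no compact component, and so it has zero capacity. Thus there are smooth functions $0\leq\chi_k\leq1$ vanishing near $Z$, such that $\chi_k\to1$ almost everywhere and $d\chi_k\to0$ in $L^2_{loc}(Y\setminus B)$. If $a$ is smooth with compact support in $Y\setminus B$, then $\nabla(\chi_ka)\to\nabla a$ in $L^2$.

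The forms $d^c\psi$ and $dd^c\psi$ are bounded on compact subsets of $Y\setminus Z$. This has two consequences. First, $\|b+\nabla a\|_{\kappa_{s'}}\to\|b+\nabla a\|_\kappa$ as $s'\to0$, for each smooth $a$ with compact support in $U$. Hence
$$\limsup_{s'\to0}\nu_{\kappa_{s'}}(b)\leq\nu.$$
Secondly, $dd^c\psi\wedge b=\nabla(d^c\psi\wedge b)$, and $d^c\psi\wedge b$ is $L^2$. Proposition \ref{propconv} (2) now gives $\nu_{\kappa_s}(b)\leq e^{2Ns}\nu$. We take $b_1=b+\nabla a$ with norm close to this infimum.
\end{proof}

Next we construct a representative close to $\Delta$. Let $f_i$ be sections of $H$ generating the ideal of the image of $\Delta$ in $W$. For $0<\delta\leq1$ set
$$\phi_\delta=\frac12\log\Big(\sum|f_i|^2+\delta^2\Big),\qquad \kappa^\delta=\kappa+dd^c\phi_\delta.$$
The form $\eta_\delta=\omega+2dd^c\phi_\delta$ is the pull-back of the Fubini--Study form by the map $(f_i/\delta:g_j)$. In particular $dd^c\phi_\delta\geq-\omega/2$. For small $\delta$, let $T_\delta\subset Y$ be the compact neighbourhood of $\Delta$ formed by those components of $\{\sum|f_i|^2\leq\delta^2\}$ which meet $\Delta$.

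\begin{lem}\label{lemin}
There is a constant $C_0$ such that, for all small $\delta$, the class $\beta$ has a representative $\beta_\delta$ supported in $T_\delta$ with $\|\beta_\delta\|^2_{\kappa^\delta}\leq C_0$.
\end{lem}

\begin{proof}
By transversality, we can cover $\Delta$ by finitely many charts with coordinates $(y,v)\in\C^{N-n}\times\C^n$, in which $\Delta=\{v=0\}$, $B=\{y_1\cdots y_r=0\}$, and one of the $g_j$, say $g_0$, is bounded away from zero. On $T_\delta$ the affine coordinates $f_i/(\delta g_0)$ and $g_j/g_0$ are bounded. So $\eta_\delta$ is uniformly equivalent there to
$$\delta^{-2}\sum|d(f_i/g_0)|^2+\sum|d(g_j/g_0)|^2.$$
The functions $f_i/g_0$ generate the same ideal as the $v_j$, and $|v|=O(\delta)$ on $T_\delta$. It follows that on $T_\delta$, uniformly in $\delta$, the metric $\kappa^\delta$ is equivalent to the product of $\delta^{-2}|dv|^2$ and a Poincar\'e metric in $y$. In particular, the volume of $T_\delta$ for $\kappa^\delta$ is bounded.

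Identify a neighbourhood of $\Delta$ smoothly with a neighbourhood of the zero section in the normal bundle. Choose a Thom form $\tau$ with sufficiently small support, and let $\tau_\delta$ be its pull-back by the dilation of ratio $1/\delta$. It is supported in $T_\delta$. Its coefficients in the frame $dy$, $d\bar y$, $dv/\delta$, $d\bar v/\delta$ are uniformly bounded. Hence so is its pointwise norm for $\kappa^\delta$. Since $e$ is bounded, we can take $\beta_\delta=\tau_\delta\otimes e$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propkey}]
Fix $m\geq8$ and $\epsilon>0$. Set $s=4/m$, and let $\psi$ and $b_1$ be as above. Choose $C$ so large that
$$s\psi>\phi_\delta-C+2\quad\text{on }\supp b_1,\text{ for all }\delta\leq1.$$
On $T_\delta$ we have $s\psi\leq u/m\leq2\log\delta+O(1)$, while $\phi_\delta\geq\log\delta$. So we can fix $\delta$ small enough that
$$s\psi<\phi_\delta-C-2\quad\text{on }T_\delta.$$
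In particular, $b_1$ and $\beta_\delta$ have disjoint supports.

Let $\Psi$ be a regularized maximum of $s\psi$ and $\phi_\delta-C$, which equals the larger of the two wherever they differ by at least $2$, see \cite[Lemma I.5.18]{Dem}. By Lemma \ref{lempoles} (2), we have $\Psi=\phi_\delta-C$ outside a compact subset of $Y\setminus Z$. As $\phi_\delta$ comes from $W$, the function $\Psi$ is smooth on $Y$ and has bounded derivatives. Moreover $dd^c\Psi\geq-\omega/2$, because both functions satisfy this inequality.

Hence $\kappa'=\kappa+dd^c\Psi$ is a K\"ahler form on $Y\setminus B$, mutually bounded with $\kappa$, and $\kappa'-\kappa$ has a bounded primitive. By Proposition \ref{propconv} (1), and by continuity at the two ends of the segment, we get $\nu_{\kappa'}(\beta)=\nu$.

Now $\kappa'=\kappa_s$ near $\supp b_1$, and $\kappa'=\kappa^\delta$ near $T_\delta$. For every real $t$ the form $(1-t)b_1+t\beta_\delta$ represents $\beta$. Therefore
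$$\nu\leq(1-t)^2\big(e^{8N/m}\nu+\epsilon\big)+t^2C_0.$$
The numbers $\nu$ and $C_0$ do not depend on $m$ and $\epsilon$. Letting $m\to\infty$ and $\epsilon\to0$, we get $\nu\leq(1-t)^2\nu+t^2C_0$ for all $t$. For small $t>0$ this forces $\nu=0$.
\end{proof}

\section{Proof of Theorem \ref{thm2}}\label{s4}

First we show that the hypersurface sections remove the compact subvarieties of $\tX$.

\begin{lem}\label{lemcut}
Let $X$ be a projective variety of dimension at most $n$, and let $\tX$ be a Galois covering with $d(\tX)\leq d$, where $d\geq1$. If $H$ is a very general hypersurface of degree $n$, then the compact analytic subsets of the inverse image of $X\cap H$ have dimension at most $d-1$.
\end{lem}

\begin{proof}
Call an irreducible subvariety $F\subset X$ {\it small} if the pull-back of $\tX$ to the normalization of $F$ has finite monodromy. The small subvarieties are exactly the images of the irreducible compact analytic subsets of $\tX$.

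Partition the Chow varieties of irreducible $d$-dimensional subvarieties of $X$ into countably many irreducible locally closed pieces, over each of which the normalizations form an algebraic, topologically locally trivial family. Smallness is constant on each piece. Let $T$ be a piece parametrizing small subvarieties.

We claim that only finitely many members of $T$ pass through a given point $x$. Otherwise there are a smooth curve $T'$ with a non-constant map to $T$, and a section of the induced family of normalizations $\mathcal F\to T'$ which is mapped to $x$. The group $\pi_1(\mathcal F)$ is generated by the fundamental groups of a fibre and of this section, so its image in $\G$ is finite. The image of $\mathcal F$ in $X$ is dense in an irreducible subvariety $F$ of dimension $d+1$. For a dominant morphism of normal varieties, the image of the fundamental group has finite index. This follows from generic local triviality and \cite[Theorem 2.1]{ADH}. Applying it to the normalizations of $\mathcal F$ and $F$, we see that $F$ is small, a contradiction.

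It follows that $\dim T\leq n-d$. On the other hand, containing a given subvariety of positive dimension imposes at least $n+1$ conditions on hypersurfaces of degree $n$. So a general $H$ contains no member of $T$, and a very general $H$ contains no small subvariety of dimension $d$.
\end{proof}

We now use the notation of Theorem \ref{thm2}, and we set $c=d+1\leq n$. Write $P=\IC(L)$, where $L$ is a simple local system on a smooth Zariski open set $X^\circ\subset X$. After shrinking $X^\circ$, choose a projective resolution $\rho:M\to X$ which is an isomorphism over $X^\circ$, such that $D=M\setminus X^\circ$ is a simple normal crossing divisor, with components $D_j$.

Choose Whitney stratifications of $M$ and $X$, adapted to the $D_j$ and to $P$, for which $\rho$ is a stratified map. The successive hypersurfaces are transversal to the strata. Hence $M'=\rho^{-1}(X')$ is smooth and transversal to the strata of $D$, and the map $\rho':M'\to X'$ is stratified for the induced stratifications. Also
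$$P'=P|_{X'}[-c]$$
is the intersection complex of the local system $L'=L|_{X'\cap X^\circ}$. By Lemma \ref{lemcut}, we have $d(\tX')=0$.

Let $Y_0$ and $\Delta_0$ be as in section \ref{s1}. We give $X\times X'$ the product stratification. The hypothesis on the compact subvarieties of $\tX$ is used in the following lemma.

\begin{lem}\label{lemdim}
Let $Q$ be a perverse sheaf on $X\times X'$ which is constructible for the product stratification. Then the following hold.
\begin{enumerate}
\item $H^k_{\Delta_0}(Y_0,Q)=0$ for $k<c$.
\item Every compact analytic set $Z_0\subset Y_0$ has dimension less than $n$, and satisfies $H^k(Z_0,Q|_{Z_0})=0$ for $k\geq c$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $S\times S'$ be a stratum, with $a=\dim S$ and $a'=\dim S'$. The restriction and the exceptional restriction of $Q$ to this stratum have locally constant cohomology sheaves, in degrees at most $-a-a'$ and at least $-a-a'$ respectively.

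The stratum meets the graph of $X'\subset X$ only if $S'\subset S$. In that case $a'=a-c$, and the intersection is a submanifold of complex codimension $a$ in $S\times S'$. The exceptional restriction of $Q$ to this submanifold therefore lies in degrees at least $-a-a'+2a=c$. Induction on the strata gives (1).

The fibres of $Y_0\to X$ and of $Y_0\to X'$ are isomorphic to $\tX'$ and to $\tX$ respectively. So the fibres of $Z_0\to X$ are finite, and those of $Z_0\to X'$ have dimension at most $d$. In particular $\dim Z_0\leq n-c+d=n-1$. The part $Z_1$ of $Z_0$ lying over $S\times S'$ has dimension at most $\min(a,a'+d)$, and hence $2\dim Z_1\leq a+a'+d$. It follows that $H^k_c(Z_1,Q|_{Z_1})=0$ for $k>d$. Induction on the strata gives (2).
\end{proof}

The graph of $M'\subset M$ is not transversal to the boundary of $M\times M'$, so we pass to the logarithmic product. Let $W$ be the blow-up of $M\times M'$ along the product of the ideals of the subvarieties $D_j\times(D_j\cap M')$. Locally these ideals have the form $(x_j,y_j)$, for disjoint pairs of coordinates. So $W$ is smooth, of dimension $N=2n-c$, and the complement $B$ of $X^\circ\times(X'\cap X^\circ)$ in $W$ is a simple normal crossing divisor. On $W\setminus B$ we consider
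$$V=L^\vee\boxtimes L',$$
with the metric induced by a metric on $L$ as in Theorem \ref{thmM} (1).

Let $g:W\to X\times X'$ be the natural map and let $Y\to W$ be the pull-back of the covering $Y_0$. We denote the proper map $Y\to Y_0$ by $g$ as well. Since $N\geq n$, Lemma \ref{lemdim} (2) shows that $Y$ has no compact component. The strict transform of the graph of $M'\subset M$ lifts to a compact subvariety $\Delta\cong M'$ of $Y$ lying over $\Delta_0$.

\begin{lem}\label{lemlog}
The submanifold $\Delta$ is transversal to the strata of $B$. The identity section of $V|_{\Delta\setminus B}=L'^\vee\otimes L'$ extends to a flat section $e$ of bounded norm on the complement of $B$ in a neighbourhood of $\Delta$.
\end{lem}

\begin{proof}
Choose local coordinates $x_1,\dots,x_n$ on $M$ such that $M'=\{x_j=0,\ j>n-c\}$ and $D=\{x_1\cdots x_r=0\}$, with $r\leq n-c$. Let $y_1,\dots,y_{n-c}$ be the induced coordinates on $M'$. Near $\Delta$, coordinates on $Y$ are given by the $y_j$ together with
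$$v_j=\frac{x_j}{y_j}-1\ \ (j\leq r),\qquad v_j=x_j-y_j\ \ (r<j\leq n-c),\qquad v_j=x_j\ \ (j>n-c).$$
In these coordinates $\Delta=\{v=0\}$ and $B=\{y_1\cdots y_r=0\}$, which proves the first claim.

In each such chart the identity extends uniquely to a flat section, by parallel transport along the segments from $(y,0)$ to $(y,v)$. These local extensions glue in a neighbourhood of $\Delta$. The projection of $\partial/\partial v_j$ to $M'$ is zero. Its projection to $M$ is $(1+v_j)^{-1}x_j\,\partial/\partial x_j$ if $j\leq r$, and $\partial/\partial x_j$ otherwise. By Theorem \ref{thmM} (2), parallel transport along the segments changes norms by a bounded factor. As the identity has constant norm on $\Delta\setminus B$, the section $e$ is bounded.
\end{proof}

We are now in the setting of section \ref{s3}. Since $2n-N=c$, we obtain a class
$$\beta\in H^{c}_\Delta(Y,\IC(V)).$$

\begin{lem}\label{lemzero}
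The class $\beta$ restricts to zero on every compact analytic set $Z\subset Y$.
\end{lem}

\begin{proof}
Set $K=Rg_*\IC(V)$. Along a product of strata of $(M,D)$ and $(M',D\cap M')$, the pair $(W,B)$ and its map to $M\times M'$ are locally trivial. So the direct image of $\IC(V)$ on $M\times M'$ is constructible for the product stratification. The map $\rho\times\rho'$ is proper and stratified. Hence $K$ and its perverse cohomology sheaves are constructible for the product stratification of $X\times X'$.

The class $\beta$ defines a class in $H^c_{\Delta_0}(Y_0,K)$. By Lemma \ref{lemdim} (1), we have $H^c_{\Delta_0}(Y_0,{}^p\tau_{\geq1}K)=0$. So this class comes from $H^c_{\Delta_0}(Y_0,{}^p\tau_{\leq0}K)$. The set $Z_0=g(Z)$ is compact and analytic, and Lemma \ref{lemdim} (2) gives
$$H^c\big(Z_0,({}^p\tau_{\leq0}K)|_{Z_0}\big)=0.$$
Thus $\beta$ vanishes in $H^c(Z_0,K|_{Z_0})$. By proper base change it vanishes on $g^{-1}(Z_0)$, and hence on $Z$.
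\end{proof}

By Proposition \ref{propkey}, the class $\beta$ is negligible in $H^c_c(Y,\IC(V))=H^c_c(Y_0,K)$. The map $g$ is an isomorphism over $X^\circ\times(X'\cap X^\circ)$. So, by Theorem \ref{thmM} (4), the intersection complex of $V$ on $X\times X'$ is a direct summand of $K$. This intersection complex is $\DD P\boxtimes P'$. Let
$$\pi:K\longrightarrow\DD P\boxtimes P'$$
be a projection which is the identity over that open set. By \eqref{eqgraph},
$$\pi(\beta)\in H^c_{\Delta_0}(Y_0,\DD P\boxtimes P')=\Hom(P',P').$$
An endomorphism of the intersection complex $P'$ is determined by its restriction to $X'\cap X^\circ$. There $\pi(\beta)$ is the product of the Thom class of the graph with the identity of $L'$. Hence $\pi(\beta)=\pm\id$, and the image of $\pi(\beta)$ in compactly supported cohomology is $\pm\gamma_P$. It follows that $\gamma_P$ is negligible. Theorem \ref{thm2} now follows from Lemma \ref{lemkernel}.

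\section{Proof of Theorem \ref{thm1} and of Corollaries \ref{cor1}, \ref{cor2} and \ref{cor3}}\label{s5}

We begin with Theorem \ref{thm1}. By \eqref{eqdual}, it is enough to treat negative degrees. By the weakly exact sequence, we may assume that $P$ is simple. We replace $X$ by the support of $P$, which does not increase $d=d(\tX)$, and we set $n=\dim X$. The cohomology sheaves of $P$ vanish in degrees less than $-n$, so there is nothing to prove if $n\leq d$.

Suppose that $n>d$, and let $X=X^0\supset X^1\supset\dots\supset X^{d+1}=X'$ be the successive sections in Theorem \ref{thm2}. By transversality, each $P|_{X^j}[-j]$ is perverse. By Lemma \ref{lemlef}, the map
$$\oH^k(X^j,P|_{X^j})\longrightarrow\oH^k(X^{j+1},P|_{X^{j+1}})$$
is injective for $k<-j$. So $\oH^k(X,P)\to\oH^k(X',P|_{X'})$ is injective for $k<-d$. It is also zero, by Theorem \ref{thm2}. This proves the vanishing.

For the sharpness, let $F\subset X$ be the image of an irreducible compact analytic subset of $\tX$ of dimension $d=d(\tX)$, and let $P$ be the intersection complex of $F$. The image $\Phi$ of $\pi_1(F_{reg})$ in $\G$ is finite. The group $H^{-d}(X,P\otimes\mathcal N\G)$ is the module of $\Phi$-invariants of $\mathcal N\G$, which has dimension $1/|\Phi|$. Since $P$ is self-dual, we get $b^{(2)}_{\pm d}(X,P)=1/|\Phi|>0$. This completes the proof of Theorem \ref{thm1}.

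\medskip

For Corollary \ref{cor1}, note that a perverse sheaf in characteristic zero is defined over a finitely generated field, which embeds in $\C$. Extension of scalars preserves both perversity and the Euler characteristic. Applying Theorem \ref{thm1} and \eqref{eqchi} to the universal covering gives
$$\chi(X,P)=b^{(2)}_0(X,P)\geq0.$$

\medskip

In Corollary \ref{cor2}, claim (1) is the case $P=\IC(L)$. For (2), the complex $\C_X[n]$ lies in ${}^pD^{\leq0}$. So it is an iterated extension of complexes $Q[l]$ with $Q$ perverse and $l\geq0$, and these have no $L^2$-cohomology in positive degrees. Under the hypotheses of (3), the complex $\C_X[n]$ is itself perverse.

\medskip

Finally we prove Corollary \ref{cor3}. L\"uck's approximation theorem holds for complexes of finitely generated free $\C\G$-modules, by A. Jaikin-Zapirain \cite{J}. Applied to $C(P)$, it says that
$$\lim_{j\to\infty}\frac{\dim H^k(X_j,P)}{[\G:\G_j]}=b^{(2)}_k(X,P),$$
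and (1) follows from Theorem \ref{thm1}.

For (2), let $P$ be the complex perverse sheaf underlying $\mathcal M$. By M. Saito's strictness theorem \cite{Sa}, the hypercohomology of $\gr^F_p\DR(\mathcal M)$ on $X_j$ is $\gr^F_pH^*(X_j,P)$. Coherent Euler characteristics are multiplicative in finite \'etale coverings. Therefore
$$[\G:\G_j]\,\chi\big(X,\gr^F_p\DR(\mathcal M)\big)=\sum_k(-1)^k\dim\gr^F_pH^k(X_j,P)\geq-\sum_{k\neq0}\dim H^k(X_j,P).$$
We divide by $[\G:\G_j]$, let $j\to\infty$, and apply (1).

\end{document}
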